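\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Cantor's theorem along a subsequence]{A logarithmic threshold for Cantor's uniqueness theorem along a subsequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bary conjectured that the partial sums of a nontrivial trigonometric series can tend to zero everywhere along a subsequence $n_k$ only if $n_k$ grows faster than exponentially. We show that they can do so whenever $(n_{k+1}-n_k)/\log n_k\to\infty$, and that they cannot if this ratio is bounded. When the gaps are large compared with $\sqrt{n_k}$, the anti-analytic part of the series may be $C^\infty$. It may be absent if and only if $n_{k+1}/n_k$ is unbounded.
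\end{abstract}
\maketitle

\section{RESULTS}

By Cantor's theorem, the partial sums $S_n(x)=\sum_{|l|\le n}c(l)e^{ilx}$ of a nontrivial trigonometric series
\begin{equation}\label{eq:series}
\sum c(l)e^{ilx}
\end{equation}
cannot tend to zero at every point. Kozlov \cite{K50} discovered that they can do so along an increasing sequence of positive integers:
\begin{equation}\label{eq:null}
\lim_{k\to\infty}S_{n_k}(x)=0\quad\text{for every }x.
\end{equation}
In 1960 Bary \cite{B60} gave an example in which $n_k$ grows just a little faster than a geometric progression, and conjectured that this cannot be improved. Kozma and Olevski\u\i{} recall the conjecture as open in \cite[\S1.2]{KO20}, and announce there that no example exists if $n_{k+1}-n_k=o(\log k)$. To our knowledge, no case between such gaps and bounded ratios $n_{k+1}/n_k$ had been decided. We show that uniqueness fails in almost all of this range.

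\begin{thm}\label{thm:log}
If
\[
\frac{n_{k+1}-n_k}{\log n_k}\to\infty,
\]
then some nontrivial real series \eqref{eq:series} satisfies \eqref{eq:null}.
\end{thm}

With longer gaps, the negative frequencies need to contribute very little.

\begin{thm}\label{thm:smooth}
If $(n_{k+1}-n_k)/\sqrt{n_k}\to\infty$, then some nontrivial series \eqref{eq:series} satisfies both \eqref{eq:null} and
\[
\sum_{l<0}|l|^p|c(l)|<\infty\quad\text{for all }p.
\]
\end{thm}

The logarithm in Theorem \ref{thm:log} is exact.

\begin{thm}\label{thm:unique}
If $n_{k+1}-n_k=O(\log n_k)$, then only the trivial series satisfies \eqref{eq:null}.
\end{thm}

Thus Cantor's theorem holds along $n_k=\lfloor k\log k\rfloor$ and fails along $\lfloor k\log k\log\log k\rfloor$, $k^2$ and $2^k$. Theorems \ref{thm:log} and \ref{thm:unique} decide every sequence for which $(n_{k+1}-n_k)/\log n_k$ has a limit, finite or infinite.

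Bary's prediction becomes correct when the anti-analytic part is removed altogether.

\begin{thm}\label{thm:analytic}
A nontrivial series with $c(l)=0$ for $l<0$ satisfying \eqref{eq:null} exists if and only if $\sup n_{k+1}/n_k=\infty$.
\end{thm}

For such series, \cite[\S1.2]{KO20} announces uniqueness when $n_{k+1}-n_k\le n_k/\log^2n_k$, and an example of Bary's type. The ``if'' part of Theorem \ref{thm:analytic} follows that classical pattern. We do not claim that $\sqrt{n_k}$ in Theorem \ref{thm:smooth} is best possible.

As in Bary's problem, no bound on the coefficients is assumed. The condition $c(l)\to0$ leads to a different question: then \eqref{eq:null} is possible for some very sparse $n_k$, but not when $n_{k+1}=n_k^{1+o(1)}$, see \cite{KO20}.

Two lemmas in our construction use a device from Kozma and Olevski\u\i{} \cite{KO04}. To obtain a null series with smooth anti-analytic part they use $F=\exp(f+i\widetilde f)$, where $f$ is positive on a small set and, away from it, negative on a more than logarithmic scale. The Taylor series of $F$ and the Fourier series of its boundary values then differ by a nontrivial series which lives on the small set.

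We use a similar exponential at each index $n_k$. If $f$ has the size of a large multiple of $\log n_k$, then off a short arc $F$ is smaller than a prescribed negative power of $n_k$. Yet $F$ is essentially a polynomial of degree $O(\log n_k)$, so it fits into a gap. From it we get an anti-analytic $u$ and an analytic $v$ which nearly agree off the arc. Outside that arc, the block $e^{in_kx}(u-v)$ changes $S_{n_k}$ and has almost no effect on the other sums in \eqref{eq:null}. What accumulates on the arc is collapsed onto a finite set, and later blocks, placed on other arcs, correct the resulting partial sums. These finite sets are loosely analogous to the random Cantor set of \cite{KO04}.

Lemmas \ref{lem:cauchy} and \ref{lem:transfer} below are quantitative Runge theorems of a classical kind, see \cite{W}, and the use of an exponential factor in such formulas goes back to Carleman. The proof of Theorem \ref{thm:unique} adapts a quadratic inequality from \cite{KO20}.

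\section{Construction}

We identify the circle with $\T=\{|z|=1\}$. The norm $\|\cdot\|$ is the supremum on $\T$ for functions and the total variation for measures, and $\widehat\mu(l)=\int w^{-l}d\mu(w)$. We write $S_n(T)$ for the partial sums of a series $T$, and $\spec$ for the set of its frequencies.

Theorems \ref{thm:log} and \ref{thm:smooth} are proved together, as Case 1 and Case 2. Put
\[
\begin{array}{llll}
\text{Case 1:}&\lambda(n)=\log n,&\cR w=2\re w,&\Phi\equiv1;\\[3pt]
\text{Case 2:}&\lambda(n)=\sqrt n,&\cR w=w,&\Phi(\zeta)=\int\cosh(t\sqrt\zeta)\,\beta(t)\,dt,
\end{array}
\]
where $\beta\in C_c^\infty(-1,1)$ is nonnegative with integral $1$. In Case 2 we have $\Phi(\zeta)=\sum\alpha_m\zeta^m$ with $\alpha_0=1$ and $0\le\alpha_m\le1/(2m)!$. On the negative axis this function is bounded by $1$ and decreases faster than any power.

Let $\cN=\{n_k\}$, and for $n\in\cN$ let $g(n)$ be the distance from $n$ to the rest of $\cN$. In both cases $\lambda(n)\ge\log n$ and
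\begin{equation}\label{eq:gap}
g(n)/\lambda(n)\to\infty.
\end{equation}
For the gap to the left of $n_k$, note that either $n_k\le2n_{k-1}$ or this gap exceeds $n_k/2$.

\subsection{The ingredients}
Given a finitely supported measure $\mu$ on $\T$ and $L\ge1$, let $T[\mu,L]$ be the series with coefficients
\[
t(l)=\Phi(l/L)\widehat\mu(l).
\]
For every $n\ge1$ there is a measure $\sigma$ in $\mathbb C$, carried within distance $2/\sqrt n$ of $\supp\mu$, such that
\begin{equation}\label{eq:rep}
t(l)=\int w^{-l}d\sigma\quad(l\in\mathbb Z),\qquad
\int|w|^{-l}d|\sigma|\le e^{2\lambda(n)}\|\mu\|\quad(|l|\le n).
\end{equation}
In Case 1 take $\sigma=\mu$. In Case 2 use the Borel transform:
\[
\Phi(\zeta)=\frac1{2\pi i}\oint_{|s|=1/\sqrt n}e^{s\zeta}\sum_{m\ge0}\frac{\alpha_m\,m!}{s^{m+1}}\,ds=:\int e^{s\zeta}d\nu(s),
\qquad\|\nu\|\le e^{\sqrt n},
\]
and let $\sigma$ be the image of $\mu\times\nu$ under $(y,s)\mapsto ye^{-s/L}$.

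The next three lemmas are proved in Section \ref{sec:est}.

\begin{lem}\label{lem:cauchy}
Let $X,E\subset\T$ be disjoint compact sets, $A\subset E$ a finite set, and $a\ge1$. There are $C$ and $0<d<\frac12\dist(X,E)$ with the following property. Let $\lambda\ge1$, let $\sigma$ be a measure on $\{w\in\mathbb C:\dist(w,E)\le d\}$ with $\|\sigma\|\le e^{a\lambda}$, and let $|b_y|\le e^{a\lambda}$ for $y\in A$. Then there is a trigonometric polynomial $u$ with $\spec u\subset[-C\lambda,0]$, $\|u\|\le e^{C\lambda}$ and
\[
\Big|u(z)-\int\frac{z\,d\sigma(w)}{z-w}\Big|\le e^{-a\lambda}\quad(z\in X),\qquad
|u(y)-b_y|\le e^{-a\lambda}\quad(y\in A).
\]
\end{lem}

\begin{lem}\label{lem:transfer}
Let $J$ be an open arc and $a\ge1$. There are $C$ and an open set $V\subset\mathbb C\setminus\{0\}$ containing $\T\setminus J$ with the following property. If $\lambda\ge1$, $\spec u\subset[-a\lambda,0]$ and $\|u\|\le e^{a\lambda}$, then there is a polynomial $v$ with
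\[
\spec v\subset[1,C\lambda],\qquad\|v\|\le e^{C\lambda},\qquad|u-v|\le e^{-a\lambda}\ \text{ on }V.
\]
\end{lem}

\begin{lem}\label{lem:atoms}
Let $H\in C^\infty(\T)$, $N,p\ge1$ and $\varepsilon>0$. There are $L\ge1$ and a measure $\mu$ on a finite subset of $\supp H$, real if $H$ is real, such that $\|\mu\|\le\|H\|$ and the coefficients of $T[\mu,L]$ satisfy
\[
\sum_{|l|\le N}|t(l)-\widehat H(l)|<\varepsilon
\quad\text{and, in Case 2,}\quad
\sum_{l<0}|l|^p|t(l)-\widehat H(l)|<\varepsilon.
\]
\end{lem}

\subsection{The parameters}\label{sec:par}
Fix pairwise disjoint open arcs $I_0,I_1,\dots$, smaller open arcs $J_j$, and smooth functions $0\le\chi_j\le1$ with $\chi_j=1$ on $J_j$ and $\supp\chi_j\subset I_j$. Our series will be
\[
\sum_{j\ge0}T_j,\qquad T_j=T[\mu_j,L_j],
\]
where the support $K_j$ of $\mu_j$ is a finite subset of $\supp\chi_j$. In Case 1 all $\mu_j$ will be real. The coefficients of $T_j$ are denoted $t_j(l)$. To start, let $\mu_0$ be the unit mass at a point of $J_0$, and put $L_0=1$, $C_0=0$, $N_0=5$.

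Stage $j\ge1$ will treat the indices in $\cN_j=\cN\cap[N_j,N_{j+1})$. Its parameters are defined as follows. Put
\[
A_j=K_0\cup\dots\cup K_{j-2}\quad(A_1=\emptyset),\qquad E_j=A_j\cup\supp\chi_{j-1}.
\]
Choose $0<r_j<1/j$ so that for each $i\le j-2$ the $r_j$-neighbourhood of $K_i$ in $\T$ lies in $I_i$. Let
\[
X_j=\{z\in\T\setminus(I_{j-1}\cup I_j):\dist(z,A_j)\ge r_j\},\qquad
a_j=j+5+\max_{i<j}C_i.
\]
Lemma \ref{lem:cauchy} for $X_j,E_j,A_j,a_j$ gives $d_j$ and a constant $C$. Lemma \ref{lem:transfer} for $J_j$ and $a=\max(C,a_j)$ gives $V_j$ and a second constant. Let $C_j$ be the larger of the two constants.

By Cauchy's estimates for the first $j+2$ derivatives, there is $B_j\ge1$ such that, for $n\ge1$ and $\psi$ holomorphic in $V_j$,
\begin{equation}\label{eq:B}
\sum_l(1+|l|)^j\,\big|\big((1-\chi_j)z^n\psi\big)^{\wedge}(l)\big|\le B_jn^{j+2}\sup_{V_j}|\psi|.
\end{equation}
Using \eqref{eq:gap}, choose an integer $N_j>\max(N_{j-1},8^jB_j,4/d_j^2)$ such that
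\begin{equation}\label{eq:fit}
C_j\lambda(n)<\min(g(n),n)\qquad(n\in\cN,\ n\ge N_j).
\end{equation}
Note that these parameters depend on $\mu_0,\dots,\mu_{j-2}$, but not on $\mu_{j-1}$.

\subsection{The inductive step}
Let $j\ge1$ and suppose that $T_0,\dots,T_{j-1}$ are known, with
\begin{equation}\label{eq:mass}
\|\mu_i\|\le4\sum_{m\in\cN_i}e^{C_i\lambda(m)}\qquad(1\le i<j).
\end{equation}
By the last remark, the parameters of stages $j$ and $j+1$ can already be fixed, so $\cN_j$ is known.

Put $U_j=T_0+\dots+T_{j-1}$ and let $n\in\cN_j$. By \eqref{eq:mass},
\[
\sum_{i<j}\|\mu_i\|\le5N_j\exp\big(\lambda(n)\max_{i<j}C_i\big)\le e^{(a_j-4)\lambda(n)}.
\]
So \eqref{eq:rep} gives a measure $\sigma_n$, carried within distance $d_j$ of $E_j$, with
\[
\widehat{U_j}(l)=\int w^{-l}d\sigma_n\quad(l\in\mathbb Z),\qquad
\int|w|^{-l}d|\sigma_n|\le e^{(a_j-2)\lambda(n)}\quad(|l|\le n).
\]
In particular $\|S_n(U_j)\|\le e^{a_j\lambda(n)}$. Define
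\[
G_n(z)=\int\frac{z\,w^{-n}}{z-w}\,d\sigma_n(w).
\]

Apply Lemma \ref{lem:cauchy} with $\lambda=\lambda(n)$, $d\sigma=-w^{-n}d\sigma_n$ and $b_y=-y^{-n}S_n(U_j)(y)$, the last number being halved in Case 1. Call the result $u_n$, and let $v_n$ be obtained from it by Lemma \ref{lem:transfer}. Then
\begin{gather}
\spec u_n\subset[-C_j\lambda(n),0],\quad\spec v_n\subset[1,C_j\lambda(n)],\quad
\|u_n\|,\|v_n\|\le e^{C_j\lambda(n)},\label{eq:spec}\\
|u_n+G_n|\le n^{-a_j}\ \text{ on }X_j,\qquad
|\cR(z^nu_n)+S_n(U_j)|\le2n^{-a_j}\ \text{ on }A_j,\label{eq:cancel}\\
|u_n-v_n|\le n^{-a_j}\ \text{ on }V_j.\label{eq:uv}
\end{gather}
Set
\[
D_j=\cR\sum_{n\in\cN_j}z^n(u_n-v_n).
\]
Since $a_j\ge j+5$, \eqref{eq:B} and \eqref{eq:uv} give
\[
\sum_l(1+|l|)^j\,|\widehat{D_j}(l)-\widehat{\chi_jD_j}(l)|\le2B_j\sum_{n\ge N_j}n^{-3}\le\frac{B_j}{N_j}\le8^{-j}.
\]

Let $T_j$ be given by Lemma \ref{lem:atoms} with $H=\chi_jD_j$, $N=N_{j+1}$, $p=j$ and $\varepsilon=8^{-j}$. Then \eqref{eq:mass} holds for $i=j$, and
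\begin{equation}\label{eq:low}
\sum_{|l|\le N_{j+1}}|t_j(l)-\widehat{D_j}(l)|\le4^{-j}.
\end{equation}
In Case 2 all frequencies of $D_j$ are positive, by \eqref{eq:fit}, and therefore
\begin{equation}\label{eq:neg}
\sum_{l<0}|l|^j|t_j(l)|\le4^{-j}.
\end{equation}
This completes the induction.

\section{Estimates}\label{sec:est}

\subsection{The blocks}
In the next two proofs, $C$ and $C'$ denote various constants independent of $\lambda$.

\begin{proof}[Proof of Lemma \ref{lem:cauchy}]
Take a real trigonometric polynomial $f$ with $f<-1$ on $X$ and $f>0$ on $E$. Then $h=f-i\widetilde f$ is a polynomial in $1/z$. Choose $d<\frac12\min(1,\dist(X,E))$ so that $\re h>0$ within distance $d$ of $E$. With $F=e^{\Lambda h}$, put
\[
u_0(z)=\int\Big(1-\frac{F(z)}{F(w)}\Big)\frac{z}{z-w}\,d\sigma(w).
\]
The singularity at $z=w$ is removable, so $u_0$ is holomorphic on the Riemann sphere without $0$. On $X$ it differs from the integral in the lemma by at most $d^{-1}e^{a\lambda-\Lambda}$. Take $\Lambda=C\lambda$ to make this less than $\frac13e^{-a\lambda}$. We have $|u_0|\le e^{C'\lambda}$ on $|z|=\frac14$, and hence on $|z|\ge\frac14$.

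For $y\in A$, fix a polynomial $\ell_y$ in $1/z$ equal to $1$ at $y$ and to $0$ on the rest of $A$. The function
\[
u_1(z)=u_0(z)+\sum_{y\in A}(b_y-u_0(y))\,\ell_y(z)\,e^{\Lambda'(h(z)-h(y))}
\]
takes the values $b_y$ on $A$. On $X$ each exponential is at most $e^{-\Lambda'}$. So $|u_1-u_0|\le\frac13e^{-a\lambda}$ on $X$ if $\Lambda'$ is a large enough multiple of $\lambda$.

Again $|u_1|\le e^{C\lambda}$ on $|z|\ge\frac14$, so the coefficient of $z^{-m}$ in $u_1$ is at most $4^{-m}e^{C\lambda}$. Deleting the terms with $m>C'\lambda$ changes $u_1$ on $\T$ by at most $\frac13e^{-a\lambda}$, and gives $u$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:transfer}]
Take a real trigonometric polynomial $f$ of mean zero with $f<-1$ off $J$. Then $h=f+i\widetilde f$ is a polynomial in $z$ and $h(0)=0$. Let
\[
V=\{z:\tfrac12<|z|<2,\ \re h(z)<-1\},
\]
and fix $0<\rho\le\frac14$ such that $|h|\le\frac12$ on $|z|=\rho$. Put $F=e^{\Lambda h}$, and let $q=\sum_{m\ge0}q_mz^{-m}$ be the part of the Laurent series of $u/F$ with nonpositive powers. Then
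\[
v_0=u-Fq=F\cdot(u/F-q)
\]
is entire and vanishes at $0$.

On $|z|=\rho$ we have $|u/F|\le M:=(e/\rho)^{a\lambda}e^{\Lambda/2}$. Hence $|q_m|\le\rho^mM$, and $|q|\le2M$ on $|z|\ge\frac12$. On $V$ this gives
\[
|u-v_0|\le2(e/\rho)^{a\lambda}e^{-\Lambda/2}\le\tfrac12e^{-a\lambda}
\]
for a suitable $\Lambda=C\lambda$. Finally $|v_0|\le e^{C\lambda}$ on $|z|=4$. So a Taylor polynomial $v$ of degree at most $C'\lambda$ approximates $v_0$ within $\frac12e^{-a\lambda}$ on $|z|\le2$.
\end{proof}

\subsection{The atoms}

\begin{proof}[Proof of Lemma \ref{lem:atoms}]
Let $\mu=Q^{-1}\sum_{y^Q=1}H(y)\delta_y$ and $L=\sqrt Q$, and let $Q\to\infty$. Since $\widehat\mu(l)=\sum_r\widehat H(l+rQ)$, the difference $\widehat\mu(l)-\widehat H(l)$ decreases faster than any power of $Q$, uniformly for $|l|\le Q/2$. Also $\Phi(l/L)\to1$ for each $l$. So the first sum tends to zero.

In Case 2, $|\Phi|\le1$ on the negative axis. Thus the part $-Q/2\le l<0$ of the second sum tends to zero by dominated convergence. For $l<-Q/2$ we have $|l|/L\ge\sqrt{|l|/2}$. There $t(l)$ and $\widehat H(l)$ are both $O(|l|^{-p-2})$, uniformly in $Q$, so this part tends to zero too.
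\end{proof}

\subsection{The coefficients and smoothness}
By \eqref{eq:fit} and \eqref{eq:spec}, $\widehat{D_j}(0)=0$ for every $j$, and
\begin{equation}\label{eq:later}
S_n(D_j)=0\qquad(n\in\cN,\ n<N_j).
\end{equation}
Together with \eqref{eq:low}, this shows that $c(l)=\sum_{j\ge0}t_j(l)$ converges for each $l$, and that $|c(0)-1|\le\frac13$. So our series is nontrivial. In Case 1 it is real.

In Case 2 each sequence $t_j(l)$ decreases faster than any power as $l\to-\infty$, because $\Phi$ does. Use this for $j<p$ and \eqref{eq:neg} for $j\ge p$. For every $p\ge1$ we get
\begin{equation}\label{eq:smooth}
\sum_{j\ge0}\sum_{l<0}|l|^p|t_j(l)|<\infty,
\end{equation}
which is the smoothness required in Theorem \ref{thm:smooth}.

\subsection{The limit of the partial sums}
Let $n\in\cN_j$. The implied constants below do not depend on $j$, $n$ or $z$. By \eqref{eq:low} and \eqref{eq:later},
\[
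S_n=S_n(U_j)+S_n(D_j)+O(4^{-j}).
\]
By \eqref{eq:fit} and \eqref{eq:spec}, truncation at $n$ keeps the earlier blocks of $D_j$, discards the later ones, and separates $u_n$ from $v_n$. So, by \eqref{eq:uv},
\[
S_n(D_j)=\cR\Big(z^nu_n+\sum_{m\in\cN_j,\ m<n}z^m(u_m-v_m)\Big)=\cR(z^nu_n)+O(1/N_j)\quad\text{off }J_j.
\]

We claim that
\begin{equation}\label{eq:edge}
S_n(U_j)=\cR(z^nG_n)+O(1/n)\quad\text{on }X_j.
\end{equation}
In Case 1, $\sigma_n$ is a real measure on $\T$, and \eqref{eq:edge} holds with no error term because
\[
\sum_{|l|\le n}t^l=2\re\frac{t^{n+1}}{t-1}\qquad(|t|=1,\ t\ne1).
\]
In Case 2, summing a geometric series gives
\[
\sum_{l\le n}\widehat{U_j}(l)(rz)^l=(rz)^nG_n(rz)
\]
for large $r$. If $z\in X_j$, the ray $\{rz:r\ge1\}$ misses $\supp\sigma_n$. Both sides are analytic for $r>1$ and continuous for $r\ge1$, so they agree at $r=1$. The terms with $l<-n$ contribute $O(1/n)$ by \eqref{eq:smooth}. This proves \eqref{eq:edge}.

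The set $X_j\cup A_j$ does not meet $J_j$, and $N_j\ge8^j$. Combining these estimates with \eqref{eq:cancel}, we obtain
\[
S_n=O(4^{-j})\quad\text{on }X_j\cup A_j\qquad(n\in\cN_j).
\]
It remains to see that each $z\in\T$ lies in $X_j\cup A_j$ for all large $j$. If $z$ is in none of the arcs $I_i$, it lies in every $X_j$. If $z\in K_i$, it lies in $A_j$ for $j\ge i+2$. If $z\in I_i\setminus K_i$, it lies in $X_j$ once $j\ge i+2$ and $1/j<\dist(z,K_i)$. Theorems \ref{thm:log} and \ref{thm:smooth} are proved.\qed

\section{Uniqueness}

\subsection{The size of the coefficients}
Suppose that \eqref{eq:null} holds. Put $P_k=S_{n_k}$ and $M_k=\max(1,\max_{|l|\le n_k}|c(l)|)$.

\begin{lem}\label{lem:size}
Let $0<\eta<\frac12$. For all large $k$, either $M_k=M_{k-1}$ or
\[
\log M_k\le2\eta\,(n_k-n_{k-1}+\log3n_k).
\]
\end{lem}

\begin{proof}
We have $\|P_k\|\le3n_kM_k$, and the measure of $\{|P_k|>1\}$ tends to zero. Consider the polynomials $z^{n_k}P_k(z)$ and $z^{n_k}P_k(1/z)$. By the Poisson inequality for the logarithm of the modulus, for large $k$ they are bounded by $(3n_kM_k)^\eta$ on $|z|=e^{-\eta}$. Cauchy's estimate gives
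\[
|c(l)|\le e^{\eta(n_k-n_{k-1})}(3n_kM_k)^\eta\qquad(n_{k-1}<|l|\le n_k).
\]
If $M_k\ne M_{k-1}$, then $M_k$ equals one of these $|c(l)|$, and the lemma follows.
\end{proof}

\subsection{Logarithmic gaps}
We prove Theorem \ref{thm:unique}. Lemma \ref{lem:size} gives $\log M_k=o(\log n_k)$. Since $n_{k+1}/n_k\to1$,
\begin{equation}\label{eq:eta}
c(l)=O(|l|^\eta)\quad\text{for every }\eta>0.
\end{equation}
So the series defines a distribution $S$. Suppose that its support $K$ is not empty.

By Baire's theorem, every arc has a subarc on which the $P_k$ are uniformly bounded. There $S=0$ by bounded convergence, so $K$ is nowhere dense. Baire's theorem on $K$ gives an open arc $I$ such that the $P_k$ are uniformly bounded on $K'=K\cap I\ne\emptyset$. Shrinking $I$, we may assume that its endpoints are not in $K$, so $K'$ is compact.

Take $\varphi\in C_c^\infty(I)$ equal to $1$ near $K'$, and put $U=\varphi S$ and $W=S-U$. Then $\supp U=K'$, and $\supp W$ is disjoint from $\supp\varphi$. The coefficients of $U$ and $W$ satisfy \eqref{eq:eta}. Write $(U,H)=\sum\widehat U(l)\overline{\widehat H(l)}$ and
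\[
\omega(t)=\Big(\sum_{|l|\le t}|\widehat U(l)|^2\Big)^{1/2},\qquad
\tau(n)=\sum_m\frac{|\widehat U(n+m)|+|\widehat U(-n+m)|}{(1+|m|)^3}.
\]
We estimate $(U,S_n)$ in two ways. Constants may now depend on the series, on $\varphi$ and on $\eta$.

First, the Dirichlet kernel is $t^n\kappa^+(t)+t^{-n}\kappa^-(t)$, where $\kappa^+(t)=t/(t-1)$ and $\kappa^-(t)=1/(1-t)$. Let $\theta$ be a smooth function equal to $1$ near $\supp W$ and to $0$ near $\supp\varphi$. The functions $\varphi(z)\theta(w)\kappa^\pm(z/w)$ are smooth on $\T^2$. Expanding them in Fourier series and using \eqref{eq:eta} for $W$, we get
\[
\varphi\,S_n(W)=z^nR_n^++z^{-n}R_n^-,\qquad|\widehat{R_n^\pm}(m)|\le Cn^\eta(1+|m|)^{-3}.
\]
Since $(U,S_n(U))=\omega(n)^2$ and $\varphi=1$ near $\supp U$,
\begin{equation}\label{eq:first}
|(U,S_n)-\omega(n)^2|\le Cn^\eta\tau(n).
\end{equation}

Second, following \cite{KO20}, we use that $S_n$ is bounded on $K'$ for $n\in\cN$. Put $\delta=n^{-1.6}$. Take a smooth $\zeta$, equal to $1$ near $K'$ and supported within $\delta$ of it, with $\|\zeta^{(p)}\|\le C_p\delta^{-p}$ for $p\ge0$. Then $H=\zeta S_n$ satisfies
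\[
|H(x)|\le C+C\int_{x-\delta}^{x+\delta}|S_n'|.
\]
By \eqref{eq:eta}, $\|S_n'\|_2\le Cn^{1.6}$, and so $\|H\|_2\le C$. Also $|\widehat H(l)|\le C_pn^2(\delta|l|)^{-p}$ for every $p$. Hence the frequencies $|l|>n^{1.7}$ contribute $o(1)$ to $(U,H)=(U,S_n)$. As $U\ne0$, it follows that
\begin{equation}\label{eq:second}
|(U,S_n)|\le C\omega(n^{1.7})\qquad\text{for large }n\in\cN.
\end{equation}

Let $\gamma=\limsup_{t\to\infty}\log\omega(t)/\log t$, so that $0\le\gamma\le\frac12$. The upper limit along $\cN$ is the same, because $\omega$ is monotone and $n_{k+1}/n_k\to1$. Since $\tau(n)=O(n^\eta)$, \eqref{eq:first} and \eqref{eq:second} give $2\gamma\le\max(1.7\gamma,2\eta)$ for every $\eta>0$. Thus $\gamma=0$.

This lets us remove the error in \eqref{eq:first}. By Minkowski's inequality,
\[
\Big(\sum_{N\le n\le2N}\tau(n)^2\Big)^{1/2}\le2\sum_m\frac{\omega(2N+|m|)}{(1+|m|)^3}=O(N^\eta).
\]
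For large $N$, the interval $[N,2N]$ contains at least $N/(C\log N)$ elements of $\cN$. So one of them, $n=n(N)$, has $\tau(n)\le N^{-1/3}$. For these indices
\begin{equation}\label{eq:good}
(U,S_n)=\omega(n)^2+o(1).
\end{equation}
With \eqref{eq:second}, this gives a constant $B$ such that
\[
\omega(N)^2\le B\,\omega(N^{1.8})\quad\text{for all large real }N.
\]
If $\omega(N)\ge eB$ for one such $N$, iteration gives $\log\big(\omega(N^{1.8^m})/B\big)\ge2^m$ for all $m$. This contradicts $\log\omega(t)=O(\log t)$. Hence $\omega$ is bounded, that is, $U\in L^2$.

Now $U$ is carried by $K'$, where $P_k\to0$ boundedly, so $(U,P_k)\to0$. By \eqref{eq:good}, $U=0$. This contradiction proves Theorem \ref{thm:unique}.\qed

\subsection{Power series}
We prove Theorem \ref{thm:analytic}. Suppose first that $n_{k+1}/n_k$ is bounded, that $c(l)=0$ for $l<0$, and that \eqref{eq:null} holds. Lemma \ref{lem:size} gives $\log M_{k+1}=o(n_{k+1})=o(n_k)$. In particular $\sum c(l)z^l$ converges in the open disc.

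Take an arc $I$, shorter than a half circle, on which the $P_k$ are uniformly bounded. Let $\Sigma$ be the sector of the disc over the middle half of $I$. The polynomial $z^{-n_k}(P_{k+1}-P_k)$ is $O(1)$ on $I$ and at most $e^{o(n_k)}$ on $\T$. The harmonic measure of $\T\setminus I$ at a point $z\in\overline\Sigma$ is at most $C(1-|z|)$. So for large $k$
\[
|P_{k+1}(z)-P_k(z)|\le C|z|^{n_k}e^{o(n_k)(1-|z|)}\le Ce^{-n_k(1-|z|)/2}\qquad(z\in\overline\Sigma).
\]
Summing, we get $|P_k(z)|\le C/(1-|z|)$ on $\overline\Sigma$, uniformly in $k$.

We finish as in the Khinchin--Ostrowski theorem. Fix $z_0$ inside $\Sigma$. Then $\log|P_k(z_0)|$ is at most the integral of $\log|P_k|$ against the harmonic measure of $\Sigma$ at $z_0$. This measure has bounded density, since $\Sigma$ is convex. On the two radii the integrands therefore have the integrable majorant $\log(C/(1-|z|))$. On the arc they are bounded above and tend to $-\infty$. By Fatou's lemma $P_k(z_0)\to0$. So the power series vanishes in $\Sigma$, and all $c(l)$ are zero.

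Conversely, let $n_{k+1}/n_k$ be unbounded. Take the disjoint arcs $J_j$ of \S\ref{sec:par} and put $p_0=1$. Given a polynomial $p_{j-1}$, let $C$ be the constant of Lemma \ref{lem:transfer} for $J_j$ and $a=1$. Choose $k$, larger than those used before, such that
\[
n:=n_k>\max(j,\deg p_{j-1},\log\|p_{j-1}\|),\qquad n_{k+1}>(C+1)n.
\]
Apply that lemma to $u=z^{-n}p_{j-1}$ with $\lambda=n$, and put $p_j=p_{j-1}-z^nv$. The new frequencies lie in $(n_k,n_{k+1}]$, and $|p_j|\le e^{-j}$ off $J_j$.

The $p_j$ are thus sections of one power series with constant term $1$. Each $S_{n_k}$ equals some $p_j$, where $j\to\infty$ with $k$. Every point lies in at most one $J_j$, so \eqref{eq:null} holds.\qed

\end{document}
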